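\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\KL}[2]{\mathrm{KL}(#1\,\|\,#2)}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\Ham}{d_{\mathrm{Ham}}}
\newcommand{\Ising}{\mu^{\mathrm{Ising}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}

\title[Near-Linear-Time Ising Sampling up to a Small Change of Temperature]{A Near-Linear-Time Sampler for Zero-Field Ferromagnetic Ising Models, up to a Small Change of Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

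\begin{document}

\begin{abstract}
We sample the zero-field ferromagnetic Ising model on any graph with $m$ edges, at any temperature, in time $\widetilde O(m/\delta)$, where $\delta$ is a relative error in the inverse temperature.
The algorithm is the random-cluster Glauber dynamics started from the empty set, and the analysis covers all cluster weights $1\leq q\leq2$.
For $1\leq q<2$ it also gives convergence in total variation, with no change of temperature, after $\widetilde O(mn^{1/3})$ steps on any $n$-vertex graph.
The main tool is a robust form of Holley's inequality whose constants do not depend on the graph.
\end{abstract}

\maketitle

\section{Introduction}

The ferromagnetic Ising model can be sampled in polynomial time on every graph and at every temperature, even at a phase transition.
This paper asks what can be done in nearly linear time.

Throughout, $G=(V,E)$ is a connected loopless multigraph with $n\geq2$ vertices and $m$ edges.
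For $\beta>1$, the zero-field ferromagnetic Ising distribution is
\[
  \Ising_\beta(\sigma)\propto\beta^{|\{uv\in E\,:\,\sigma_u=\sigma_v\}|},
  \qquad \sigma\in\{-1,1\}^V,
\]
so the inverse temperature is proportional to $\log\beta$.
For $A\subseteq V$, put $\sigma_A:=\prod_{v\in A}\sigma_v$ and let $\langle\sigma_A\rangle_\beta$ be its mean.
These correlations determine the distribution.

Polynomial-time sampling goes back to Jerrum and Sinclair \cite{JS93} and Randall and Wilson \cite{RW99}.
Feng, Guo, and Zhang \cite{FGZ26} recently reduced the running time to $\widetilde O(m+n^2)$.
Near-linear time has been reached under extra assumptions, such as an external field bounded away from zero \cite{CZ23}, or a temperature in the tree-uniqueness regime, threshold included \cite{Mia26}.

There is a reason to expect trouble in general.
The variance of the energy bounds the relaxation time of the usual cluster dynamics from below \cite{LS89}, and it is predicted to be superlinear at the three-dimensional critical point.
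Partly on this evidence, it is conjectured in \cite{FGZ26} that the random-cluster dynamics does not mix in near-linear time.
However, a large energy variance also means that the distribution is very sensitive to the temperature.
We show that the slowdown disappears, on every graph, once the temperature only has to be resolved to a given relative precision.

\begin{theorem}\label{thm:main}
For every constant $\beta>1$ there is an algorithm that, given $G$ and $\delta,\eps\in(0,1/2)$, runs in time
\[
  O_\beta\bigl(\delta^{-1}\,m\,\log^2(m/\eps)\,\log^2 n\bigr)
\]
and outputs a random $\sigma\in\{-1,1\}^V$ such that
\[
  \langle\sigma_A\rangle_{\beta^{1-\delta}}-\eps\;\leq\;\E[\sigma_A]\;\leq\;\langle\sigma_A\rangle_\beta
  \qquad\text{for every }A\subseteq V.
\]
\end{theorem}

There is no assumption on the degrees or on the distance from criticality, and $A$ may have any size and diameter.
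Theorem~\ref{thm:main} bounds a backward error, in the sense of numerical analysis.
It does not assert that the output is close to $\Ising_\beta$ in total variation distance $\TV$.
At most temperatures, however, we can also compare the output with $\Ising_\beta$ itself.
Let $\Ham(\nu,\mu)$ be the least expected number of disagreeing spins over all couplings of $\nu$ and $\mu$.

\begin{corollary}\label{cor:forward}
Let $\nu_\beta$ be the law of the output in Theorem~\ref{thm:main}.
If $\log(\beta-1)$ is uniform in a fixed interval of length one, then for every $G$,
\[
  \E_\beta\bigl[\Ham(\nu_\beta,\Ising_\beta)\bigr]\leq(\delta+\eps)\,n\log_2 n,
  \qquad
  \E_\beta\bigl[\TV(\nu_\beta,\Ising_\beta)\bigr]\leq\eps+\delta\sqrt m .
\]
\end{corollary}

For example, take $\delta=\eps=\log^{-2}n$.
On every graph, for all but an $o(1)$ fraction of the temperatures, time $\widetilde O(m)$ then gives a configuration that agrees with an exact sample at all but $o(n)$ vertices in expectation.

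\subsection{Algorithm Overview}

We work with the random-cluster model \cite{FK72}.
Given a cluster weight $q\geq1$ and edge weights $w\in(0,\infty)^E$, it is the distribution
\[
  \mu_w(S)\propto q^{\kappa(S)}\prod_{e\in S}w_e,\qquad S\subseteq E,
\]
where $\kappa(S)$ counts the connected components, or \emph{clusters}, of $(V,S)$.
The Ising model corresponds to $q=2$.

\begin{proposition}[Edwards--Sokal coupling \cite{ES88}]\label{prop:ES}
Let $q=2$ and $w\equiv\beta-1$.
If $S\sim\mu_w$ and the clusters of $S$ receive independent uniform spins, then the resulting configuration has law $\Ising_\beta$.
\end{proposition}

Set $\chi_e(S):=1$ if the endpoints of $e$ are connected in $S\setminus\{e\}$, and $\chi_e(S):=1/q$ otherwise.
Then $\mu_w(S\cup\{e\})/\mu_w(S)=w_e\chi_e(S)$ for $e\notin S$.
One step of the \emph{Glauber dynamics} $P_w$ from $S$ picks a uniform edge $e$.
It moves to $S\cup\{e\}$ with probability
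\[
  \theta_e(S):=\frac{w_e\chi_e(S)}{1+w_e\chi_e(S)},
\]
and to $S\setminus\{e\}$ otherwise.
This chain is reversible with respect to $\mu_w$.
Our algorithm runs it from the empty set and assigns random spins to the clusters.
Its guarantee comes from the following theorem.

\begin{theorem}[Convergence up to a change of temperature]\label{thm:sandwich}
For all $q\in[1,2]$ and $W>0$ there is a constant $C$ with the following property.
Let $G$ be any graph, let $w\in(0,W]^E$ and $\delta,\eps\in(0,1/2)$, and let $(X_k)$ be the chain $P_w$ with $X_0=\emptyset$.
If
\[
  k\geq C\,\delta^{-1}\,m\log^2(m/\eps),
\]
then every increasing function $F:2^E\to[0,1]$ satisfies
\begin{equation}\label{eq:sandwich}
  \E_{\mu_{e^{-\delta}w}}[F]-\eps\;\leq\;\E[F(X_k)]\;\leq\;\E_{\mu_w}[F].
\end{equation}
If $q<2$, it is enough that $k\geq C\delta^{-1/2}m\log^{3/2}(m/\eps)$.
\end{theorem}

For $q<2$ the method also gives a total variation bound at every temperature.

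\begin{theorem}[Convergence in total variation]\label{thm:TV}
For all $q\in[1,2)$ and $W>0$ there is a constant $C$ such that, for every $G$, $w\in(0,W]^E$, and $\eps\in(0,1/2)$,
\[
  \TV\bigl(P_w^k(\emptyset,\cdot),\mu_w\bigr)\leq\eps
  \qquad\text{whenever}\qquad
  k\geq Cm\bigl(n^{1/3}\eps^{-2/3}+\log m\bigr).
\]
\end{theorem}

For $q=2$, Guo and Jerrum \cite{GJ18} proved polynomial mixing, and \cite{FGZ26} improved the bound to $O(mn\log(m/\eps))$ steps.
Both bounds hold from every initial state, and both proofs rely on even subgraphs, which are special to $q=2$.
The range $q\leq1$ is covered by log-concave polynomials \cite{ALOV24}.
For $1<q<2$ we know of no published polynomial bound on general graphs.

Both theorems rest on a robust version of Holley's inequality \cite{Hol74}.
That inequality says that $\nu$ stochastically dominates $\mu_w$ if, in every configuration, every edge has at least the conditional odds under $\nu$ that it has under $\mu_w$.
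We allow this condition to fail, and measure the failure by a sum of squares $\cD$.
We prove that $\nu$ still dominates some distribution whose relative entropy with respect to $\mu_{e^{-\delta}w}$ is $O(\cD/\delta)$.
Since $\cD$ is controlled by the rate at which the dynamics dissipates entropy, $O(m/\delta)$ steps halve the entropy at the price of a shift $\delta$ in the weights.
Logarithmically many halvings, each with a smaller shift, give Theorem~\ref{thm:sandwich}.

To prove the inequality, we explore one cluster at a time.
When an edge is less likely to be open under $\nu$ than it should be, we withhold a fraction $\gamma$ of its weight and leave it behind as an external field on the far endpoint.
We then compare this process with its mirror image, in which all fields are negated.
The quadratic terms cancel, and the remaining nonlinear terms have a common sign when $q\leq2$.
The result is a bound on $\sum\gamma^3$ with no dependence on the graph.

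Several ingredients have earlier sources.
The closest is the work of Wu and Yang \cite{WY26} on the continuity of the phase transition for $1<q<2$.
They trade edge weight for a field $x$ through the weights $1+w-e^{\pm x}$, choose $x$ so that two opening probabilities agree, and compare opposite fields.
Our Lemma~\ref{lem:tilt} is a probabilistic form of their field shift.
Their conclusion is a static inequality for distinct large clusters.
What is new here is an inequality for arbitrary distributions $\nu$, and its use to analyse dynamics.
The colouring of clusters comes from \cite{BGJ96,CM98}, and the statistic $\cA$ in Lemma~\ref{lem:cubic} is a weighted form of the one used by Aizenman, Kesten, and Newman \cite{AKN87}.
Drawing conclusions from small entropy dissipation before a chain has mixed is the theme of \cite{LMRRW24}.

\section{Preliminaries on monotonicity and entropy}

Fix $q\in[1,2]$ and an upper bound $W$ on all edge weights.
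We may assume $W\geq2$.
The letter $C$ denotes constants that depend only on $q$ and $W$ and may change from line to line.
We write $H^w_t:=e^{tm(P_w-I)}$ for the continuous-time dynamics, in which each edge is updated at rate one.

\subsection{Stochastic Domination}

Write $\xi\preceq\nu$ if there is a coupling of $Y\sim\xi$ and $X\sim\nu$ with $Y\subseteq X$.
The next facts are standard; see also \cite[Section~4.1]{FGZ26}.

\begin{lemma}\label{lem:monotone}
Let $\nu_k:=P_w^k(\emptyset,\cdot)$.
\begin{enumerate}
\item If $w'\leq w$ and $\xi\preceq\nu$, then $\xi H^{w'}_t\preceq\nu H^w_t$. Also, $\mu_{w'}\preceq\mu_w$ and $\nu_k\preceq\mu_w$.
\item There is an increasing event $B$ with $\TV(\nu_k,\mu_w)=\mu_w(B)-\nu_k(B)$.
\item If $F:2^E\to[0,1]$ is increasing and $k\geq2mt$, then $\E_{\nu_k}[F]\geq(H^w_tF)(\emptyset)-e^{-mt/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The probability $\theta_e(S)$ increases with $w_e$ and with $S$.
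Updating two chains with the same edge and the same uniform variable therefore preserves inclusion, which gives (1).
By reversibility, $\nu_k(S)/\mu_w(S)=P_w^k(S,\emptyset)/\mu_w(\emptyset)$.
This decreases with $S$, so (2) holds for $B=\{S:\nu_k(S)<\mu_w(S)\}$.
Finally, $\nu_0\preceq\nu_1$ implies $\nu_j\preceq\nu_{j+1}$ for all $j$.
The continuous-time chain makes a Poisson number of steps with mean $mt$, and this number exceeds $2mt$ with probability at most $e^{-mt/3}$.
This gives (3).
\end{proof}

\subsection{Entropy Dissipation}

The relative entropy is $\KL{\nu}{\mu}:=\E_\nu[\log(\nu/\mu)]$.
We use its nonnegativity, the chain rule, the data processing inequality, and Pinsker's inequality $2\TV(\nu,\mu)^2\leq\KL{\nu}{\mu}$.

\begin{definition}[Deficit]
Let $\nu$ be a distribution on $2^E$ with full support.
Put
\[
  \rho_e(S):=\one\{e\notin S\}\left(1-\frac{\nu(S\cup\{e\})}{w_e\chi_e(S)\,\nu(S)}\right)_+ .
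\]
The \emph{deficit} of $\nu$ with respect to $w$ is $\cD_w(\nu):=\sum_{e\in E}w_e\,\E_\nu[\rho_e^2]$.
\end{definition}

Thus $\cD_w(\nu)=0$ is exactly the hypothesis of Holley's inequality as stated above.
The dynamics always passes through distributions of small deficit.

\begin{lemma}\label{lem:dissipation}
For every distribution $\xi$ and every $T>0$ there is $s\in(0,T]$ such that
\[
  \cD_w(\xi H^w_s)\leq(2+W)\,\KL{\xi}{\mu_w}/T .
\]
\end{lemma}

\begin{proof}
For $s>0$ the law $\nu:=\xi H^w_s$ has full support.
Let $f:=\nu/\mu_w$, and let $\tau_e(S):=f(S\cup\{e\})/f(S)$ for $e\notin S$, so that $\rho_e=(1-\tau_e)_+$ on such sets.
Reversibility gives
\[
  -\frac{d}{ds}\KL{\xi H^w_s}{\mu_w}
  =\sum_{e\in E}\sum_{S\not\ni e}\nu(S)\,\theta_e(S)\,(\tau_e(S)-1)\log\tau_e(S).
\]
Since $(\tau-1)\log\tau\geq(1-\tau)_+^2$ and $\theta_e(S)\geq w_e/(2+W)$, the right-hand side is at least $\cD_w(\nu)/(2+W)$.
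Its integral over $(0,T]$ is at most $\KL{\xi}{\mu_w}$.
\end{proof}

\section{Convergence of random-cluster Glauber dynamics}

We state the robust Holley inequality and derive Theorems~\ref{thm:sandwich} and~\ref{thm:TV} from it.
We then construct a family of tilted measures and use them to prove the inequality.

\subsection{Convergence from a Robust Holley Inequality}

\begin{lemma}[Robust Holley inequality]\label{lem:Holley}
Let $\nu$ be any distribution on $2^E$ with full support, let $\cD:=\cD_w(\nu)$, and let $\delta\in[0,1]$.
There is a distribution $\xi\preceq\nu$ such that
\begin{align}
  \KL{\xi}{\mu_{e^{-\delta}w}}&\leq C\,\cD/\delta
    &&\text{if }\delta>0,\label{eq:Holley1}\\
  \KL{\xi}{\mu_{e^{-\delta}w}}&\leq C\,\cD/\sqrt\delta
    &&\text{if }\delta>0\text{ and }q<2,\label{eq:Holley2}\\
  \KL{\xi}{\mu_{e^{-\delta}w}}&\leq C\bigl(\cD+n^{1/4}\cD^{3/4}\bigr)
    &&\text{if }q<2.\label{eq:Holley3}
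\end{align}
\end{lemma}

The lemma bounds the entropy of a distribution below $\nu$, and not that of $\nu$.
Monotonicity lets us continue the analysis from this smaller distribution.

\begin{proof}[Proof of Theorem~\ref{thm:sandwich}]
The upper bound in \eqref{eq:sandwich} is in Lemma~\ref{lem:monotone}(1).
For the lower bound, let $h_j:=2^{-j}m\log(1+W)$, and let $L=O(\log(m/\eps))$ be the first index with $h_L\leq\eps^2/2$.
Put $w^j:=e^{-j\delta/L}w$.
We construct times $0=t_0<\dots<t_L$ and distributions $\xi_j$ such that
\begin{equation}\label{eq:invariant}
  \xi_j\preceq H^w_{t_j}(\emptyset,\cdot)
  \qquad\text{and}\qquad
  \KL{\xi_j}{\mu_{w^j}}\leq h_j .
\end{equation}
Since $\mu_w(\emptyset)\geq\prod_e(1+w_e)^{-1}$, we can take $\xi_0$ to be the point mass at $\emptyset$.

Suppose that $\xi_j$ is given, and let $t_{j+1}:=t_j+T_j$ with $T_j$ chosen below.
By Lemma~\ref{lem:dissipation} there is $s\in(0,T_j]$ such that $\nu:=\xi_jH^{w^j}_s$ satisfies
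\begin{equation}\label{eq:smalldeficit}
  \cD_{w^j}(\nu)\leq(2+W)h_j/T_j .
\end{equation}
Apply Lemma~\ref{lem:Holley} to $\nu$, with weights $w^j$ and shift $\delta/L$, to obtain $\xi\preceq\nu$.
Define $\xi_{j+1}:=\xi H^{w^{j+1}}_{T_j-s}$.
The domination in \eqref{eq:invariant} holds at $j+1$ by Lemma~\ref{lem:monotone}(1).
By data processing and \eqref{eq:Holley1},
\[
  \KL{\xi_{j+1}}{\mu_{w^{j+1}}}\leq\KL{\xi}{\mu_{w^{j+1}}}\leq\frac{CL}{\delta}\cdot\frac{h_j}{T_j}.
\]
This is at most $h_{j+1}$ if $T_j:=C'L/\delta$ for a large constant $C'$.
When $q<2$, \eqref{eq:Holley2} allows $T_j:=C'\sqrt{L/\delta}$ instead.

The final time is $t_L=C'L^2/\delta$, or $C'L^{3/2}/\sqrt\delta$ when $q<2$.
For large $C'$ it is at least $3\log(2/\eps)$.
Pinsker's inequality and \eqref{eq:invariant} give
\[
  (H^w_{t_L}F)(\emptyset)\geq\E_{\xi_L}[F]\geq\E_{\mu_{e^{-\delta}w}}[F]-\eps/2 .
\]
Lemma~\ref{lem:monotone}(3) now gives the lower bound for every $k\geq2mt_L$.
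\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:TV}]
Repeat the construction with $\delta=0$ and $T_j:=C'(1+(n/h_j)^{1/3})$.
By \eqref{eq:smalldeficit} and \eqref{eq:Holley3},
\[
  \KL{\xi_{j+1}}{\mu_w}\leq C\Bigl(h_j/T_j+n^{1/4}(h_j/T_j)^{3/4}\Bigr)\leq h_j/2
\]
if $C'$ is large.
Summing a geometric series gives $t_L=O(\log m+n^{1/3}\eps^{-2/3})$.
As before, for $k\geq2mt_L$, every increasing event $B$ has $P_w^k(\emptyset,B)\geq\mu_w(B)-\eps$.
Lemma~\ref{lem:monotone}(2) turns this into the total variation bound.
\end{proof}

\subsection{Tilted Explorations}

Fix weights $\lambda\in(0,W]^E$, a set $U\subseteq V$, and a root $v_0\in U$.
Let $\mu^U$ be the random-cluster measure with weights $\lambda$ on the induced graph $G[U]$.

The \emph{exploration} maintains a vertex set $K$, initially $\{v_0\}$.
Step $i$ takes the first unexamined edge of $G[U]$, in a fixed order, that has an endpoint in $K$.
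Write this edge as $e_i=u_iv_i$ with $u_i\in K$, and put $\lambda_i:=\lambda_{e_i}$.
The step is \emph{internal} if $v_i$ is already in $K$.
The edge is declared open or closed, and if it is open then $v_i$ is added to $K$.
The exploration stops when no such edge remains.

The \emph{history} at step $i$ is the list of earlier declarations, and it determines $e_i$.
A \emph{rule} $x$ assigns a real number $x_i<\log(1+\lambda_i)$ to each history at which the exploration has not stopped.

A configuration $S$ on $G[U]$ drives the exploration by declaring $e_i$ open exactly when $e_i\in S$.
The final set $K$ is then the cluster of $v_0$.
For each other cluster $B$ of $(U,S)$, put $x(B):=\sum_{i:\,v_i\in B}x_i$; only closed steps contribute to this sum.
Define
\[
  g_i(z):=\log\frac{1+\lambda_i-e^z}{\lambda_i},
  \qquad
  \ell(z):=\log\frac{e^z+q-1}{q}-\frac zq,
\]
and
\begin{equation}\label{eq:Lambda}
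  \Lambda_x(S):=\sum_{i\text{ open}}g_i(x_i)+\sum_{i\text{ closed}}\chi_{e_i}(S)\,x_i+\sum_{B\neq K}\ell(x(B)).
\end{equation}

\begin{lemma}\label{lem:tilt}
For every rule $x$, the formula $\pi_x(S):=\mu^U(S)e^{\Lambda_x(S)}$ defines a probability distribution.
Under $\pi_x$, given the history, step $i$ is open with probability
\[
  \alpha_i\cdot\frac{1+\lambda_i-e^{x_i}}{1+\lambda_i}.
\]
Here $\alpha_i\in(0,1]$ depends only on the history and on $x_1,\dots,x_{i-1}$, and $\alpha_i=1$ at internal steps.
\end{lemma}

\begin{proof}
Sample $S\sim\mu^U$.
Activate the cluster of $v_0$, activate each other cluster independently with probability $1/q$, and let $R$ be the set of active vertices.
The probability of a compatible pair $(S,R)$ is proportional to $(q-1)^{j}\prod_{e\in S}\lambda_e$, where $j$ is the number of inactive clusters.
Hence, given $R$ and the edges outside $G[R]$, the edges of $G[R]$ are independent, and $e$ is open with probability $\lambda_e/(1+\lambda_e)$.
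All edges between $R$ and $U\setminus R$ are closed.

We can therefore generate $(S,R)$ in three stages: first $R$, then the edges examined by the exploration, and then the remaining edges.
Modify the second stage as follows.
If $v_i\in R$, open $e_i$ with probability $(1+\lambda_i-e^{x_i})/(1+\lambda_i)$ and close it with probability $e^{x_i}/(1+\lambda_i)$.
If $v_i\notin R$, close it as before.
The result is again a probability distribution, and the probability of $(S,R)$ has been multiplied by
\[
  \prod_{i\text{ open}}e^{g_i(x_i)}\prod_{i\text{ closed},\ v_i\in R}e^{x_i}.
\]
Average the second product over the original activation of the clusters of $S$.
This gives
\[
  \prod_{i\text{ closed},\ v_i\in K}e^{x_i}\ \prod_{B\neq K}\frac{e^{x(B)}+q-1}{q}.
\]
At a closed step, $\chi_{e_i}(S)$ is $1$ if $v_i$ lies in the final set $K$, and $1/q$ otherwise.
So the new marginal law of $S$ is $\pi_x$.

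The second claim holds with $\alpha_i:=\Pr(v_i\in R\mid\text{history})$ in the modified process.
This is positive because $R=U$ has positive probability and is compatible with every history.
It equals one at internal steps because $K\subseteq R$.
\end{proof}

We now choose rules that withhold a fraction of each edge weight.
Assign a number $\gamma_i\in[0,1)$ to each history, and put $a_i:=\log(1+\lambda_i\gamma_i)$.
Then $a$ is a rule, and
\begin{equation}\label{eq:basic}
  \frac{\gamma_i}{1+W}\leq\frac{a_i}{\lambda_i}\leq\gamma_i,
  \qquad
  \pi_a(i\text{ open}\mid\text{history})=\alpha_i\,\frac{\lambda_i(1-\gamma_i)}{1+\lambda_i}.
\end{equation}

\begin{lemma}\label{lem:cubic}
With all expectations taken under $\pi_a$, let
\[
  \cA:=\E\Bigl[\sum_{i\text{ closed}}\chi_{e_i}(S)\,a_i-\sum_{i\text{ open}}\frac{a_i}{\lambda_i}\Bigr].
\]
Then
\begin{align}
  \frac13\,\E\sum_{i\text{ open}}(a_i/\lambda_i)^3&\leq\cA,\label{eq:cubic}\\
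  \KL{\pi_a}{\mu^U}&\leq\E\sum_i\lambda_i\gamma_i^2,\label{eq:KL1}\\
  \KL{\pi_a}{\mu^U}&\leq C\Bigl(\cA+\E\sum_i\lambda_i\gamma_i^3\Bigr)\qquad\text{if }q<2.\label{eq:KL2}
\end{align}
\end{lemma}

\begin{proof}
There are finitely many histories, so $sa$ is a rule for all real $s$ in an open interval containing $[-1,1]$.
By Lemma~\ref{lem:tilt},
\[
  \varphi(s):=\E_{\pi_a}[\Lambda_{sa}]=\KL{\pi_a}{\mu^U}-\KL{\pi_a}{\pi_{sa}}
\]
is maximised at $s=1$.
Thus
\begin{equation}\label{eq:phi}
  \varphi(1)=\KL{\pi_a}{\mu^U},\qquad\varphi'(1)=0,\qquad\varphi(-1)\leq\varphi(1).
\end{equation}

We first prove \eqref{eq:cubic}.
Expanding the logarithm gives $g_i(z)=-\sum_{j\geq1}\frac{e^{jz}-1}{j(1+\lambda_i)^j}$.
We have $\sum_{j\geq1}(1+\lambda)^{-j}=1/\lambda$ and $\sum_{j\geq1}j^2(1+\lambda)^{-j}=(1+\lambda)(2+\lambda)/\lambda^3\geq2/\lambda^3$.
Since $\sinh z\geq z+z^3/6$ for $z\geq0$,
\[
  \frac{g_i(-a_i)-g_i(a_i)}2=\sum_{j\geq1}\frac{\sinh(ja_i)}{j(1+\lambda_i)^j}
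  \geq\frac{a_i}{\lambda_i}+\frac13\Bigl(\frac{a_i}{\lambda_i}\Bigr)^3 .
\]
Put $\psi(z):=\ell(-z)-\ell(z)$.
Substituting \eqref{eq:Lambda} into $\varphi(-1)\leq\varphi(1)$ gives
\begin{equation}\label{eq:reflection}
  \frac13\,\E\sum_{i\text{ open}}(a_i/\lambda_i)^3+\frac12\,\E\sum_{B\neq K}\psi(a(B))\leq\cA .
\end{equation}
For $z\geq0$,
\begin{equation}\label{eq:skew}
  e^{\ell(-z)}-e^{\ell(z)}=\frac2q\left((q-1)\sinh\frac zq-\sinh\frac{(q-1)z}{q}\right)\geq0,
\end{equation}
because $0\leq q-1\leq1$ and $\sinh$ is convex on $[0,\infty)$.
Hence $\psi(a(B))\geq0$, and \eqref{eq:cubic} follows.

Next we prove \eqref{eq:KL1}, by writing $\varphi(1)=\varphi(1)-\varphi'(1)$.
The terms of \eqref{eq:Lambda} indexed by closed steps are linear, so they cancel.
Each cluster contributes $\ell(z)-z\ell'(z)$ at $z=a(B)$, which is nonpositive because $\ell$ is convex and $\ell(0)=0$.
An open step contributes
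\[
  g_i(a_i)-a_ig_i'(a_i)
  =\log(1-\gamma_i)+\frac{a_i}{\lambda_i}\cdot\frac{1+\lambda_i\gamma_i}{1-\gamma_i}
  \leq-\gamma_i+\frac{\gamma_i(1+\lambda_i\gamma_i)}{1-\gamma_i}
  =\frac{(1+\lambda_i)\gamma_i^2}{1-\gamma_i}.
\]
Multiplying by the opening probability in \eqref{eq:basic} proves \eqref{eq:KL1}.

For \eqref{eq:KL2}, we write instead
\begin{equation}\label{eq:twophi}
  2\varphi(1)=2\varphi(1)-\varphi'(1)
  =\cA+\E\sum_{i\text{ open}}k_i+\E\sum_{B\neq K}\zeta(a(B)),
\end{equation}
where $k_i:=2g_i(a_i)-a_ig_i'(a_i)+a_i/\lambda_i$ and $\zeta(z):=2\ell(z)-z\ell'(z)$.
Dropping the index $i$,
\[
  (1-\gamma)k=2(1-\gamma)\log(1-\gamma)+\frac a\lambda\,(2-\gamma+\lambda\gamma).
\]
Insert the bounds
\[
  (1-\gamma)\log(1-\gamma)\leq-\gamma+\frac{\gamma^2}2+\frac{\gamma^3}2,
  \qquad
  \frac a\lambda\leq\gamma-\frac{\lambda\gamma^2}2+\frac{\lambda^2\gamma^3}3 .
\]
The linear and quadratic terms cancel, which leaves $(1-\gamma)k\leq C\gamma^3$.
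By \eqref{eq:basic}, the second term of \eqref{eq:twophi} is at most $C\,\E\sum_i\lambda_i\gamma_i^3$.

For the third term, we claim that $\zeta\leq C\psi$ on $[0,\infty)$ when $q<2$.
If $q=1$, both functions vanish.
If $1<q<2$, then \eqref{eq:skew} is strict for $z>0$, so $\zeta/\psi$ is continuous on $(0,\infty)$.
We have $\ell(0)=\ell'(0)=0$ and $\ell'''(0)=(q-1)(q-2)/q^3\neq0$, so Taylor's theorem gives $\zeta/\psi\to1/2$ as $z\to0$.
As $z\to\infty$, we have $\zeta(z)/z\to(q-1)/q$ and $\psi(z)/z\to(2-q)/q>0$.
The ratio is therefore bounded, as claimed.
By \eqref{eq:reflection}, the third term of \eqref{eq:twophi} is at most $C\cA$.
\end{proof}

\subsection{Proof of the robust Holley inequality}

We thin a sample from $\nu$ so that the exploration of each of its clusters follows a tilted law.
The deficit then bounds $\cA$ from above, while Lemma~\ref{lem:cubic} bounds it from below.

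\begin{proof}[Proof of Lemma~\ref{lem:Holley}]
Let $\lambda:=e^{-\delta}w$ and $X\sim\nu$.
We build $Y\subseteq X$ in rounds, starting from $U=V$.
A round runs the exploration in $G[U]$ from the first vertex of $U$, and then removes the final set $K$ from $U$.
We continue until $U$ is empty.
Every edge of $G$ is examined exactly once, so we number the steps $1,\dots,m$ across all rounds.
Let $\cF_i$ be generated by the declarations before step $i$.
Let $Y$ be the set of edges declared open, and let $\xi$ be its law.

The declarations and the numbers $\gamma_i$ are defined together, recursively.
At step $i$, let $\alpha_i$ be the number from Lemma~\ref{lem:tilt}, computed from the history of the current round and its earlier values $a_j=\log(1+\lambda_j\gamma_j)$.
Put
\[
  b_i:=\Pr(e_i\in X\mid\cF_i),\qquad
  c_i:=\frac{\alpha_i\lambda_i}{1+\lambda_i},\qquad
  \gamma_i:=\Bigl(1-\frac{b_i}{c_i}\Bigr)_+ .
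\]
Declare $e_i$ open if $e_i\in X$ and a fresh coin with success probability $\min\{1,c_i/b_i\}$ succeeds.
Otherwise declare it closed.

For a fixed sequence of earlier declarations, its probability given $X$ does not depend on whether $e_i\in X$.
Pairing each $S\not\ni e_i$ with $S\cup\{e_i\}$ therefore gives
\begin{equation}\label{eq:pairing}
  b_i=\E\left[\one\{e_i\notin X\}\,\frac{\nu(X\cup\{e_i\})}{\nu(X)}\ \middle|\ \cF_i\right].
\end{equation}
Since $\nu$ has full support, this implies $0<b_i<1$, and so $\gamma_i\in[0,1)$.
Step $i$ is open with conditional probability
\[
  p_i:=\min\{b_i,c_i\}=c_i(1-\gamma_i)\in(0,1).
\]
In particular every history occurs, so each round defines a rule $a$.
By \eqref{eq:basic}, given the earlier rounds, the declarations of a round have the same law as under $\pi_a$.

Now we sum Lemma~\ref{lem:cubic} over the rounds.
Define
\[
  y_i:=\E[\one\{e_i\notin Y\}\chi_{e_i}(Y)\mid\cF_i],\qquad
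  \cA^*:=\E\sum_{i=1}^m a_i\Bigl(y_i-\frac{p_i}{\lambda_i}\Bigr),\qquad
  M_j:=\E\sum_{i=1}^m\lambda_i\gamma_i^j .
\]
At a closed step, $\chi_{e_i}(Y)$ is determined by the declarations of the same round.
Hence $\cA^*$ is the expected sum of the quantities $\cA$ over the rounds.
At the start of a round, all edges between $U$ and $V\setminus U$ have been declared closed.
So $\mu_\lambda$, conditioned on the declared states, restricts to $\mu^U$ on $G[U]$.
By the chain rule and data processing, $\KL{\xi}{\mu_\lambda}$ is at most the expected sum of $\KL{\pi_a}{\mu^U}$ over the rounds.
Lemma~\ref{lem:cubic} thus gives
\begin{equation}\label{eq:summed}
  \frac13\,\E\sum_ip_i(a_i/\lambda_i)^3\leq\cA^*,
\end{equation}
and
\begin{equation}\label{eq:KLsummed}
  \KL{\xi}{\mu_\lambda}\leq M_2,\qquad\qquad
  \KL{\xi}{\mu_\lambda}\leq C(\cA^*+M_3)\quad\text{if }q<2 .
\end{equation}

We next bring in the deficit.
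Let $r_i:=\E[\rho_{e_i}(X)\mid\cF_i]$ and $\cS:=\E\sum_i\lambda_i\gamma_ir_i$.
Each edge is examined once, so Jensen's inequality and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CS}
  \E\sum_i\lambda_ir_i^2\leq\cD,\qquad\cS\leq\sqrt{M_2\,\cD}.
\end{equation}
Consider a step with $\gamma_i>0$.
Its coin always succeeds, so $p_i=b_i$, and $e_i\notin Y$ exactly when $e_i\notin X$.
For $e\notin X$, the definition of $\rho_e$ and the inclusion $Y\subseteq X$ give
\[
  \frac{\nu(X\cup\{e\})}{\nu(X)}\geq w_e\chi_e(X)(1-\rho_e(X))\geq w_e\bigl(\chi_e(Y)-\rho_e(X)\bigr).
\]
Substituting this into \eqref{eq:pairing} yields
\begin{equation}\label{eq:consistency}
  y_i\leq e^{-\delta}\,\frac{p_i}{\lambda_i}+r_i\qquad\text{whenever }\gamma_i>0 .
\end{equation}
Steps with $\gamma_i=0$ have $a_i=0$.
Using $a_i\leq\lambda_i\gamma_i$ and $1-e^{-\delta}\geq\delta/2$, we obtain
\begin{equation}\label{eq:Aupper}
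  \cA^*\leq\cS-\frac\delta2\,\E\sum_ip_i\,\frac{a_i}{\lambda_i}.
\end{equation}
Together with \eqref{eq:summed} and \eqref{eq:basic}, this shows that $\E\sum_ip_i(\delta\gamma_i+\gamma_i^3)\leq C\cS$.

We want this bound with $\lambda_i$ in place of $p_i$.
Since $\chi_e\geq1/2$ and $p_i\leq W/(1+W)$, we have $y_i\geq1/(2(1+W))$.
By \eqref{eq:consistency},
\begin{equation}\label{eq:lambdap}
  \lambda_i\leq2(1+W)(p_i+\lambda_ir_i)\qquad\text{whenever }\gamma_i>0 .
\end{equation}
Multiply by $\delta\gamma_i+\gamma_i^3$, and bound this factor by $2\gamma_i$ in the term containing $r_i$.
Summing gives the central estimate
\begin{equation}\label{eq:master}
  \delta M_1+M_3\leq C\cS .
\end{equation}

Suppose that $\delta>0$.
Since $2\sqrt\delta\,\gamma^2\leq\delta\gamma+\gamma^3$, \eqref{eq:master} and \eqref{eq:CS} give $\sqrt\delta\,M_2\leq C\sqrt{M_2\cD}$.
Hence
\[
  M_2\leq C\cD/\delta\qquad\text{and}\qquad\cS\leq C\cD/\sqrt\delta .
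\]
The first bound and \eqref{eq:KLsummed} prove \eqref{eq:Holley1}.
If $q<2$, then for every $\delta\in[0,1]$, \eqref{eq:KLsummed}, \eqref{eq:Aupper}, and \eqref{eq:master} give
\begin{equation}\label{eq:KLS}
  \KL{\xi}{\mu_\lambda}\leq C\cS .
\end{equation}
So the second bound proves \eqref{eq:Holley2}.

It remains to prove \eqref{eq:Holley3}.
Call step $i$ \emph{regular} if it is not internal, $\gamma_i>0$, and $r_i\leq1/(4(1+W))$.
At a regular step, \eqref{eq:lambdap} gives $\lambda_i\leq4(1+W)p_i$.
Every open step that is not internal adds a vertex to $K$, so there are at most $n$ of them in total.
Therefore
\[
  \E\sum_{i\text{ regular}}\lambda_i\leq4(1+W)n .
\]
Every other step satisfies $\gamma_i\leq4(1+W)r_i$.
This is clear if $\gamma_i=0$ or $r_i>1/(4(1+W))$.
At an internal step with $\gamma_i>0$, we have $p_i=\lambda_i(1-\gamma_i)/(1+\lambda_i)$ and $y_i=1-p_i\geq1/(1+\lambda_i)$.
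Then \eqref{eq:consistency} gives $r_i\geq\gamma_i/(1+\lambda_i)$.

Apply H\"older's inequality with exponents $6,3,2$ to the regular steps, and use \eqref{eq:CS} and \eqref{eq:master}.
We get
\[
  \cS\leq C\cD+Cn^{1/6}M_3^{1/3}\cD^{1/2}\leq C\cD+Cn^{1/6}\cS^{1/3}\cD^{1/2}.
\]
Hence $\cS\leq C(\cD+n^{1/4}\cD^{3/4})$, and \eqref{eq:KLS} completes the proof.
\end{proof}

\section{Proof of the main theorem}

The explorations and the shifted weights appear only in the analysis.
The algorithm runs a single chain with fixed weights.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q=2$ and $w\equiv\beta-1$.
Run $P_w$ from $\emptyset$ for the $k=O_\beta(\delta^{-1}m\log^2(m/\eps))$ steps required by Theorem~\ref{thm:sandwich}.
Output the configuration $\sigma$ obtained by giving the clusters of $X_k$ independent uniform spins.

We implement the chain as in \cite{CZ23,FGZ26}.
A step needs at most one edge deletion, one connectivity query, and one edge insertion.
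Starting from the empty graph, the data structure of \cite{HLT01} performs each of these in $O(\log^2n)$ amortised time.
Parallel edges are handled by a counter for each adjacent pair of vertices.
Assigning the spins takes $O(m)$ time, so the running time is as stated.

For $A\subseteq V$, let $F_A(S)$ be the indicator that every cluster of $S$ contains an even number of vertices of $A$.
This function is increasing, and $\E[\sigma_A\mid X_k]=F_A(X_k)$.
By Proposition~\ref{prop:ES}, $\langle\sigma_A\rangle_{\beta'}$ is the mean of $F_A$ under $\mu_{\beta'-1}$ for every $\beta'>1$.
Bernoulli's inequality gives
\[
  \beta^{1-\delta}-1\leq(1-\delta)(\beta-1)\leq e^{-\delta}w .
\]
The two bounds now follow from \eqref{eq:sandwich} and Lemma~\ref{lem:monotone}(1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:forward}]
Write $\beta=1+e^s$, let $\mu^s$ be the random-cluster measure with $q=2$ and $w\equiv e^s$, and let $I$ be the interval in which $s$ is uniform.
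If $\phi:\mathbb R\to[0,M]$ is nondecreasing, then
\begin{equation}\label{eq:average}
  \int_I\bigl(\phi(s)-\phi(s-\delta)\bigr)\,ds\leq\delta M .
\end{equation}

For the first bound, couple $X_k$ with $Z\sim\mu^s$ so that $X_k\subseteq Z$.
In each cluster of $Z$, select a largest cluster of $X_k$, breaking ties by a fixed order.
Give the whole cluster of $Z$ the spin that $\sigma$ assigns to the selected cluster.
By Proposition~\ref{prop:ES}, this is an exact sample from $\Ising_\beta$.
It can differ from $\sigma$ at $v$ only if the cluster of $v$ is at least twice as large in $Z$ as in $X_k$.

Let $\Phi(S)$ be the sum over $v\in V$ of the binary logarithm of the size of the cluster of $v$.
This function is increasing, with values in $[0,n\log_2n]$.
The number of disagreements is at most $\Phi(Z)-\Phi(X_k)$.
By \eqref{eq:sandwich}, its mean is at most
\[
  \E_{\mu^s}[\Phi]-\E_{\mu^{s-\delta}}[\Phi]+\eps\,n\log_2n .
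\]
Now apply \eqref{eq:average}.

For the second bound, Lemma~\ref{lem:monotone}(2), \eqref{eq:sandwich}, and Proposition~\ref{prop:ES} give
\begin{equation}\label{eq:conditioning}
  \TV(\nu_\beta,\Ising_\beta)\leq\eps+\TV(\mu^s,\mu^{s-\delta}).
\end{equation}
Let $N(s)$ be the mean number of open edges under $\mu^s$.
By Pinsker's inequality,
\[
  4\,\TV(\mu^s,\mu^{s-\delta})^2\leq\KL{\mu^s}{\mu^{s-\delta}}+\KL{\mu^{s-\delta}}{\mu^s}=\delta\bigl(N(s)-N(s-\delta)\bigr).
\]
By \eqref{eq:average}, the right-hand side has mean at most $\delta^2m$.
Jensen's inequality finishes the proof.
\end{proof}

\section{Concluding remarks}

The restriction $q\leq2$ is essential only in \eqref{eq:skew}, and it is unlikely to be removable.
Suppose that Theorem~\ref{thm:sandwich} held for some rational $q>2$, with any polynomial dependence on $1/\delta$.
Taking $\delta=\eps/m$ would give a polynomial-time sampler in total variation, and hence an FPRAS for the partition function.
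Goldberg and Jerrum \cite{GJ12} showed that this approximation problem is $\#\mathrm{BIS}$-hard.

Inequality \eqref{eq:conditioning} bears on the conjecture in \cite{FGZ26} that the dynamics can need superlinear time.
From the empty set, the chain can be slow only where the stationary distribution itself changes quickly with the temperature.
We do not settle whether some other algorithm samples every Ising ferromagnet in near-linear time and in total variation.

By monotonicity, the lower bound in \eqref{eq:sandwich} holds from every initial state.
We do not know the matching statement from above, namely that after $\widetilde O(m/\delta)$ steps from the all-open configuration the chain is approximately dominated by $\mu_{e^\delta w}$.
In that direction the cubic term in \eqref{eq:reflection} has the wrong sign.

\begin{thebibliography}{LMRRW24}

\bibitem[AKN87]{AKN87}
M.~Aizenman, H.~Kesten, and C.~M. Newman,
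\emph{Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation},
Comm. Math. Phys. \textbf{111} (1987), 505--531.

\bibitem[ALOV24]{ALOV24}
N.~Anari, K.~Liu, S.~Oveis Gharan, and C.~Vinzant,
\emph{Log-concave polynomials II: High-dimensional walks and an FPRAS for counting bases of a matroid},
Ann. of Math. \textbf{199} (2024), 259--299.

\bibitem[BGJ96]{BGJ96}
B.~Bollob\'as, G.~Grimmett, and S.~Janson,
\emph{The random-cluster model on the complete graph},
Probab. Theory Related Fields \textbf{104} (1996), 283--317.

\bibitem[CM98]{CM98}
L.~Chayes and J.~Machta,
\emph{Graphical representations and cluster algorithms II},
Physica A \textbf{254} (1998), 477--516.

\bibitem[CZ23]{CZ23}
X.~Chen and X.~Zhang,
\emph{A near-linear time sampler for the Ising model with external field},
SODA, 2023.

\bibitem[ES88]{ES88}
R.~G. Edwards and A.~D. Sokal,
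\emph{Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm},
Phys. Rev. D \textbf{38} (1988), 2009--2012.

\bibitem[FGZ26]{FGZ26}
W.~Feng, H.~Guo, and Y.~Zhang,
\emph{An $\widetilde O(n^2)$-time sampler for zero-field ferromagnetic Ising models},
arXiv:2609.26197, 2026.

\bibitem[FK72]{FK72}
C.~M. Fortuin and P.~W. Kasteleyn,
\emph{On the random-cluster model. I. Introduction and relation to other models},
Physica \textbf{57} (1972), 536--564.

\bibitem[GJ12]{GJ12}
L.~A. Goldberg and M.~Jerrum,
\emph{Approximating the partition function of the ferromagnetic Potts model},
J. ACM \textbf{59} (2012), no.~5, Art.~25.

\bibitem[GJ18]{GJ18}
H.~Guo and M.~Jerrum,
\emph{Random cluster dynamics for the Ising model is rapidly mixing},
Ann. Appl. Probab. \textbf{28} (2018), 1292--1313.

\bibitem[HLT01]{HLT01}
J.~Holm, K.~de Lichtenberg, and M.~Thorup,
\emph{Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity},
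J. ACM \textbf{48} (2001), 723--760.

\bibitem[Hol74]{Hol74}
R.~Holley,
\emph{Remarks on the FKG inequalities},
Comm. Math. Phys. \textbf{36} (1974), 227--231.

\bibitem[JS93]{JS93}
M.~Jerrum and A.~Sinclair,
\emph{Polynomial-time approximation algorithms for the Ising model},
SIAM J. Comput. \textbf{22} (1993), 1087--1116.

\bibitem[LMRRW24]{LMRRW24}
K.~Liu, S.~Mohanty, P.~Raghavendra, A.~Rajaraman, and D.~X. Wu,
\emph{Locally stationary distributions: A framework for analyzing slow-mixing Markov chains},
arXiv:2405.20849, 2024.

\bibitem[LS89]{LS89}
X.-J. Li and A.~D. Sokal,
\emph{Rigorous lower bound on the dynamic critical exponents of the Swendsen--Wang algorithm},
Phys. Rev. Lett. \textbf{63} (1989), 827--830.

\bibitem[Mia26]{Mia26}
T.~Miao,
\emph{Near-linear-time sampling of the ferromagnetic Ising model at the tree uniqueness threshold},
arXiv:2611.04786, 2026.

\bibitem[RW99]{RW99}
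D.~Randall and D.~Wilson,
\emph{Sampling spin configurations of an Ising system},
SODA, 1999.

\bibitem[WY26]{WY26}
W.~Wu and S.~Yang,
\emph{Continuity of the phase transition for the random-cluster model with $1<q<2$},
arXiv:2612.37386, 2026.

\end{thebibliography}

\end{document}
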